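\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{epigraph}
\usepackage{hyperref}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conge}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{oss}[thm]{Remark}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\sd}{\mathbin{\triangle}}

\title{\bf Non-evasive properties separating\\ the empty and the complete digraph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-3em}

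\epigraph{\dots tamen haec in fine loquendi\\ ingeminat voces auditaque verba reportat.}{Ovid, \emph{Metamorphoses} III}

\begin{abstract}
We disprove the directed case of a conjecture from the 1970s, due to Best, van Emde Boas and Lenstra and to Rivest and Vuillemin, according to which every property that distinguishes the empty digraph from the complete one is evasive. We construct a counterexample on $n$ vertices for every $n\geq 10^{14}$.
\end{abstract}

\section{Introduction}

How much of the adjacency matrix of a digraph must be read in order to decide whether the digraph has a given property? For most natural properties, the worst case requires all $n(n-1)$ entries off the diagonal. Such properties are called \emph{evasive}. The attempt to explain why they are so common brought group actions and fixed point theorems into complexity theory, and it made non-evasiveness a standard notion of topological combinatorics, next to collapsibility and shellability.

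There are exceptions. Aanderaa observed that $O(n)$ entries suffice to decide whether some vertex receives an arc from every other vertex and sends none, see \cite{Ros}. This property fails both for the empty and for the complete digraph. The following conjecture says that the two extreme digraphs behave alike in every exception. It goes back to the 1974 report of Best, van Emde Boas and Lenstra \cite{BEL}, and it is the digraph case of the generalized Aanderaa--Rosenberg conjecture of Rivest and Vuillemin \cite{RV}. See \cite[Ch.~VIII]{Bol} for the early history of the subject.

\medskip
\noindent{\bf The Rivest--Vuillemin Conjecture for digraphs}:
\begin{center}
A property of digraphs on $n$ vertices which holds for exactly one of\\ the empty digraph and the complete digraph is evasive.
\end{center}

Every non-trivial monotone property satisfies the hypothesis, so this is a strengthening of Karp's evasiveness conjecture for digraphs. Kahn, Saks and Sturtevant \cite{KSS} proved the monotone case when $n$ is a prime power, and King \cite{King} showed that non-trivial monotone digraph properties always require $n^2/2-o(n^2)$ questions. Without monotonicity, Rivest and Vuillemin \cite{RV} proved the corresponding statement for every Boolean function with a transitive symmetry group and a prime power number of variables.

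For arbitrary transitive groups the statement is false: Illies \cite{Ill} found a counterexample with $12$ variables and cyclic symmetry. This is the earlier result closest to ours. It leaves open the case of graphs and digraphs, where $O(n^2)$ variables are subject to $n!$ symmetries. Several non-evasive properties are known in this setting, among them the scorpion graphs of \cite{BEL} and Adamaszek's example on five vertices \cite{Ada}, but to our knowledge none of them separates the two extremes. Here we show that the conjecture for digraphs fails for every large $n$, prime powers included. The undirected case and Karp's conjecture are not settled by our construction, see Remark \ref{limits}.

Our starting point is the \emph{echo}, which Bolognini and Sentinelli \cite{BS} used to disprove Simon's conjecture. They replace each vertex of a complex by two copies, and decide whether a set of copies is a face by looking only at the vertices it represents. In this way the search for a counterexample is reduced to the search for a smaller object with more accessible properties. Digraphs come with such a doubling built in, because the arcs $(u,v)$ and $(v,u)$ are two copies of the pair $\{u,v\}$. So every graph property has an echo, which is a digraph property. The echo alone does not remove evasiveness. What we add is that the choice between the two copies can record a labeling of the vertices and the reading of a clock. This allows us to dismantle the graph property by steps that need not respect any symmetry.

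Section \ref{prelim} fixes the notation. In Section \ref{fadingsec} we define \emph{fading} families of graphs and prove the two results on which the construction rests. A family of graphs of small degree with as many even as odd members is fading (Proposition \ref{fades}), and the echo of a fading property can be made non-evasive by changing it only on asymmetric digraphs (Theorem \ref{echothm}). In Section \ref{counter} we exhibit a suitable graph property and obtain the counterexamples (Theorem \ref{main}).

\section{Notation and preliminaries}\label{prelim}

Let $X$ be a finite set and $\cP\subseteq 2^X$. A player has to decide whether an unknown set $D\subseteq X$ belongs to $\cP$, by asking questions of the form ``is $x\in D$?''. Each question may depend on the previous answers. The family $\cP$ is \emph{evasive} if every strategy needs all $|X|$ questions for some $D$.

At any moment of the game, a \emph{completion} is a subset of $X$ compatible with the answers received so far. We call $x\in X$ \emph{idle} if it has not been asked and
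$$D\in\cP\iff D\sd\{x\}\in\cP\qquad\text{for every completion } D.$$
An idle element never has to be asked. So $\cP$ is non-evasive as soon as some strategy always arrives at an idle element.

A set is \emph{even} or \emph{odd} according to its cardinality, and the \emph{signed count} of $\cP$ is
$$\chi(\cP):=\sum_{D\in\cP}(-1)^{|D|}.$$
A non-evasive family has $\chi(\cP)=0$, see \cite{BEL,RV}. Indeed, the sets leading to a given final position of the game form a cube of positive dimension.

Let $[n]:=\{1,\ldots,n\}$ and let $E$ be the set of $2$-subsets of $[n]$, which we call \emph{pairs}. A \emph{graph} is a subset $G\subseteq E$, and $\deg G$ denotes its maximum degree. For $\ell<n/2$ we put
$$R_\ell:=\{\{v,v+i\}: v\in[n],\ 1\leq i\leq\ell\},$$
with addition modulo $n$. This graph is $2\ell$-regular and has $\ell n$ edges.

An \emph{arc} is an ordered pair $(u,v)$ of distinct elements of $[n]$. It \emph{lies on} the pair $\{u,v\}$ and it is \emph{opposite} to $(v,u)$. A \emph{digraph} is a set of arcs, and the \emph{complete digraph} is the set of all $n(n-1)$ arcs. A \emph{tournament} has exactly one arc on each pair. The \emph{gap} of a digraph $D$ is the graph
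$$\gamma(D):=\{p\in E:\text{no arc of $D$ lies on $p$}\}.$$

The permutations of $[n]$ act on graphs and on digraphs. A \emph{graph property}, or a \emph{digraph property}, is a family invariant under this action. The word \emph{family} alone implies no invariance. A graph or digraph is \emph{asymmetric} if it is fixed only by the identity. The conjecture of the introduction now reads as follows, with $X$ the set of arcs.

\begin{conge}[Rivest--Vuillemin Conjecture for digraphs]\label{conj}
If a digraph property on $[n]$ contains the complete digraph and does not contain the empty digraph, then it is evasive.
\end{conge}

We use one external result, the following case of Hoeffding's inequality \cite{Hoe}: among $b$ independent events of probability $1/2$, the probability that at most $b/4$ occur is at most $\exp(-b/8)$.

\section{Fading families of graphs}\label{fadingsec}

We first describe a way of emptying a family of graphs in few steps. Then we show how the echo turns these steps into a strategy.

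A \emph{domino} with \emph{direction} $e\in E$ is a set of two graphs of the form $\{G,G\sd\{e\}\}$. If $I\subsetneq E$ and $\delta:2^I\to E\setminus I$ is any map, then
$$G\mapsto G\sd\{\delta(G\cap I)\}$$
is an involution on the set of all graphs. We call its orbits the \emph{$\delta$-dominoes}. For $I=\varnothing$ they are all the dominoes with one fixed direction.

\begin{dfn}
Two families of graphs $\cM$ and $\cM'$ \emph{differ by a move} if, for some $I$ and $\delta$ as above, both $\cM\setminus\cM'$ and $\cM'\setminus\cM$ are unions of $\delta$-dominoes. A family $\cM$ is \emph{$(m,\Delta)$-fading} if there are families
$$\cM=\cM_0,\ \cM_1,\ \ldots,\ \cM_m=\varnothing,$$
all consisting of graphs of maximum degree at most $\Delta$, such that consecutive families differ by a move.
\end{dfn}

So a move adds some dominoes and removes others, and their directions can be found by looking at $I$. A move is allowed to change nothing. Moves preserve the signed count, hence a fading family has $\chi(\cM)=0$.

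\begin{ex}\label{walk}
Let $F$ be an even graph and $F'$ an odd one, with $|F\sd F'|=2q+1$. Changing the pairs of $F\sd F'$ one at a time gives distinct graphs $F=F_0,F_1,\ldots,F_{2q+1}=F'$. The family $\{F,F'\}$ is emptied by the following $2q+1$ moves, each involving a single domino. For $i=1,\ldots,q$, add $\{F_{2i-1},F_{2i}\}$ and then remove $\{F_{2i-2},F_{2i-1}\}$. Finally, remove $\{F_{2q},F_{2q+1}\}$.
\end{ex}

Large families require many dominoes to be handled at once. For this we adapt the recursion behind the switching networks of Bene\v{s} \cite{Ben}. Given $J\subseteq E$, a \emph{$J$-fibre} is the set of all graphs $G$ with a prescribed value of $G\setminus J$.

\begin{lem}\label{benes}
Let $J\subseteq E$ be non-empty, and assume that $\chi(\cM\cap\Phi)=\chi(\cM'\cap\Phi)$ for every $J$-fibre $\Phi$. Then $\cM$ can be transformed into $\cM'$ by $2|J|-1$ moves, which do not affect the $J$-fibres on which $\cM$ and $\cM'$ coincide.
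\end{lem}

\begin{proof}
Encode a family by putting a token on each of its even members and on each odd graph that is not a member. For the family $\cM$, the number of tokens in a $J$-fibre $\Phi$ is $2^{|J|-1}+\chi(\cM\cap\Phi)$. A domino carries exactly one token if and only if the family contains both or neither of its graphs. Sliding this token to the other end then amounts to removing or adding the domino. Hence any round of slides in one fixed direction is a move.

We prove by induction on $|J|$ that two configurations with the same number of tokens in each $J$-fibre are joined by $2|J|-1$ rounds with directions in $J$. If $|J|=1$, the fibres are dominoes and one round suffices. Otherwise choose $e\in J$. Suppose that a $J$-fibre has $a$ dominoes of direction $e$ with two tokens and $b$ with one token, so that it holds $s=2a+b$ tokens. By slides in direction $e$ we can leave exactly $a+\lfloor b/2\rfloor=\lfloor s/2\rfloor$ of them on graphs containing $e$. Do this in every $J$-fibre, for both configurations. The two results have the same number of tokens in each $(J\setminus\{e\})$-fibre, so they are joined by $2|J|-3$ rounds. Since rounds can be reversed, the induction is complete.

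No slide leaves its $J$-fibre. Therefore we may omit all the slides in the fibres on which $\cM$ and $\cM'$ coincide.
\end{proof}

For graphs of small degree, the signed count turns out to be the only obstruction to fading quickly.

\begin{prop}\label{fades}
Let $n\geq 4$ and $c\geq1$ be integers, put $\lambda:=\lceil c\log_2 n\rceil+1$, and assume $\lambda<n/2$. Let $\cM$ be a family of graphs of maximum degree at most $c$ with $\chi(\cM)=0$. Then $\cM$ is $(3\lambda n-1,\,3\lambda-1)$-fading.
\end{prop}

\begin{proof}
Put $J:=R_\lambda$, choose $e_0\in J$ and let $I:=J\setminus\{e_0\}$. The neighbours of a vertex $v$ in a member of $\cM$ can be listed as a $c$-tuple, padded with copies of $v$. Hence
$$|\cM|\leq n^{cn}\leq 2^{\lambda n-1}=2^{|I|}.$$
Since $\chi(\cM)=0$, we can split $\cM$ into couples $\{G_i,G_i'\}$ with $G_i$ even and $G_i'$ odd. Assign distinct subsets $X_i\subseteq I$ to the couples. For $G\in\{G_i,G'_i\}$, let $\widehat G$ be the one of the two graphs
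$$(G\setminus J)\cup X_i,\qquad (G\setminus J)\cup X_i\cup\{e_0\}$$
that has the same parity as $G$. The map $G\mapsto\widehat G$ is injective, and it preserves parity and $J$-fibres. By Lemma \ref{benes}, $2\lambda n-1$ moves transform $\cM$ into $\widehat\cM:=\{\widehat G:G\in\cM\}$. Every graph that appears along the way is contained in $G\cup J$ for some $G\in\cM$.

The graphs $\widehat G_i$ and $\widehat G_i'$ have opposite parity, both meet $I$ in $X_i$, and they differ in at most $cn+1$ pairs. Example \ref{walk} removes them by at most $cn+1$ single dominoes. All the graphs used for this meet $I$ in $X_i$ and are contained in $G_i\cup G_i'\cup J$. In particular, different couples do not interfere, and all the directions lie outside $I$. Thus performing the $\nu$-th step for all couples at once is a move: let $\delta(X_i)$ be the direction of the $\nu$-th domino of the $i$-th couple, if there is one, and let $\delta$ take the value $e_0$ elsewhere.

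We have used at most $2\lambda n+cn$ moves and graphs of maximum degree at most $2\lambda+2c$. The statement follows because $\lambda\geq 2c+1$.
\end{proof}

\subsection{Echoes of fading properties}

The next definition is the doubling of \cite{BS}, applied to the pairs of $[n]$. We place no restriction on the size of $D$, and we record the pairs that $D$ misses instead of those it meets.

\begin{dfn}
The \emph{echo} of a graph property $\cM$ is the digraph property
$$\cE_\cM:=\{D:\gamma(D)\in\cM\}.$$
\end{dfn}

Once an arc is known to be present, the opposite arc has no influence on the gap, so it is idle for $\cE_\cM$. A player who starts by asking one arc on each pair is therefore in trouble only if all the answers are negative, in which case the game for $\cM$ remains to be played. We are going to modify the echo near this single line of play. The modification has to be repeated for all $n!$ labelings of the vertices, and the following lemma keeps its copies apart. It is a variant of the argument of Erd\H{o}s and R\'enyi \cite{ER} showing that random graphs are far from symmetric.

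\begin{lem}\label{tournament}
For $i=1,2$, let $H_i$ be a $d_i$-regular graph on $[n]$ with $d_i-1\geq64\ln n$. There is a tournament $T$ with the following property. For every permutation $g\neq\id$ and for $i=1,2$, the pairs of $gH_i$ on which $T$ and $gT$ differ form a graph of maximum degree at least $(d_i-1)/16$.
\end{lem}

\begin{proof}
Orient the pairs independently and uniformly at random. Fix $i$, write $d=d_i$, and let $g$ move exactly $k\geq2$ vertices. At least $kd/2$ pairs of $gH_i$ contain a moved vertex, and at most $k/2$ of them are fixed by $g$. Discard the fixed ones. Then discard one pair from each orbit of $\langle g\rangle$ that is entirely contained in what remains. We obtain a set $B$ of at least $k(d-1)/4$ pairs which contains no whole orbit.

Order $B$ so that $g^{-1}p$ precedes $p$ whenever both are in $B$. Whether $T$ and $gT$ differ on $p$ depends only on the orientations of $p$ and $g^{-1}p$, and the outcome changes when $p$ is reversed. Moreover, the orientation of $p$ plays no role in the events of the earlier pairs. So these $|B|$ events are independent and have probability $1/2$. By Hoeffding's inequality, more than $k(d-1)/16$ of them occur, except with probability at most
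$$\exp(-k(d-1)/32)\leq n^{-2k}.$$
When they do, one of the $k$ moved vertices lies in at least $(d-1)/16$ of the corresponding pairs. At most $n^k$ permutations move exactly $k$ vertices, so the total probability of failure is at most $2\sum_{k\geq2}n^{-k}<1$.
\end{proof}

We can now prove the main result of this section.

\begin{thm}\label{echothm}
Let $\cM$ be an $(m,\Delta)$-fading graph property on $[n]$. Assume that there is an integer $L$ with
$$\max\left\{\left\lceil\frac{3m+1}{n}\right\rceil(\Delta+1),\ 2\ln n\right\}\leq L\leq\frac{n}{2000}.$$
Then there is a non-evasive digraph property $\cP$ on $[n]$ that differs from $\cE_\cM$ only on asymmetric digraphs.
\end{thm}

\begin{proof}
Put $r:=3m+1$ and note that $\Delta<L$. For each vertex $v$, the pairs $\{v,v+i\}$ with $1\leq i\leq L$ contain $\lceil r/n\rceil$ edge-disjoint stars with $\Delta+1$ edges. So we can choose edge-disjoint stars $S_1,\ldots,S_r\subseteq R_L$, each with $\Delta+1$ edges. Set
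$$S:=S_1\cup\cdots\cup S_r,\qquad H:=R_{26L}\setminus R_L,\qquad S_{r+1}:=H.$$
Then $H$ is $50L$-regular and disjoint from $S$, while $\deg S\leq 2L$ and $\deg(H\cup S)\leq 52L$. By Lemma \ref{tournament}, applied to $H$ and $E$, there is a tournament $T$ such that, for every $g\neq\id$,
\begin{itemize}
\item[(T1)] the pairs of $gH$ on which $T$ and $gT$ differ form a graph of maximum degree greater than $3L$;
\item[(T2)] the pairs on which $T$ and $gT$ differ form a graph of maximum degree greater than $108L$.
\end{itemize}
We call the arcs of $T$ \emph{forward} and all the other arcs \emph{backward}.

\medskip
\noindent\emph{Splitting the moves.} Let $\cM_0,\ldots,\cM_m$ be as in the definition of a fading family. We define families $\cN_0,\ldots,\cN_r$. Put $\cN_{3i}:=\cM_i$ for $0\leq i\leq m$, and $\cN_r:=\varnothing$. For $1\leq i\leq m$, let $\cN_{3i-2}=\cN_{3i-1}$ be obtained from $\cM_{i-1}$ by performing the $i$-th move only on the dominoes whose direction is not in $S_{3i-2}\cup S_{3i-1}$. The remaining dominoes of that move have their direction in $S_{3i-2}\cup S_{3i-1}$, hence outside $S_{3i}\cup S_{3i+1}$. Thus $\cN_0=\cM$, all the graphs involved have maximum degree at most $\Delta$, and for $1\leq j\leq r$:
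\begin{itemize}
\item[$(*)$] $\cN_{j-1}$ and $\cN_j$ differ by a move which adds or removes no domino with direction in $S_j\cup S_{j+1}$.
\end{itemize}

\medskip
\noindent\emph{The property.} We say that a digraph $D$ is \emph{aligned} if
\begin{itemize}
\item[(A1)] every backward arc of $D$ lies on a pair of $H\cup S$, and its opposite arc also belongs to $D$;
\item[(A2)] $\deg\gamma(D)\leq\Delta$.
\end{itemize}
The \emph{time} $t(D)$ of a digraph $D$ is the largest $t\in\{0,\ldots,r\}$ such that $D$ has no backward arc on $S_1\cup\cdots\cup S_t$. A permutation $g$ is a \emph{key} of $D$ if $g^{-1}D$ is aligned.

\medskip
\noindent{\bf Claim.} \emph{Suppose that $D$ and $D'$ have the same backward arcs on $E\setminus S$. If $g$ is a key of $D$ and $h$ is a key of $D'$, then $g=h$.}

\medskip
To see this, consider the graph
$$Y:=S\cup\gamma(D)\cup\gamma(D')\cup g(H\cup S)\cup h(H\cup S),$$
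which has $\deg Y\leq 2L+2\Delta+104L\leq108L$. On a pair $p\notin Y$, the digraph $D$ has exactly the arc of $gT$, and $D'$ has exactly the arc of $hT$. The backward arc on $p$ belongs to both of $D$ and $D'$ or to neither, so $gT$ and $hT$ agree on $p$. Hence $T$ and $g^{-1}hT$ agree outside $g^{-1}Y$. By (T2) we get $g=h$, which proves the Claim.

Taking $D=D'$, we see that a digraph has at most one key. So we may define $\cP$ by
$$D\in\cP\iff\begin{cases}\gamma(g^{-1}D)\in\cN_{t(g^{-1}D)}&\text{if $D$ has the key $g$,}\\ \gamma(D)\in\cM&\text{if $D$ has no key.}\end{cases}$$
If $g$ is a key of $D$, then $hg$ is a key of $hD$ for every permutation $h$. It follows that $\cP$ is a digraph property, and that a digraph with a key is asymmetric. So $\cP$ differs from $\cE_\cM$ only on asymmetric digraphs.

\medskip
\noindent\emph{The strategy.} We begin by asking all the backward arcs on $E\setminus S$. By the Claim, at most one permutation is now a key of some completion. This leaves three cases.

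\begin{enumerate}
\item \emph{No completion has a key.} Since $T$ is aligned, it is not a completion, so some backward arc has been found. On the completions, $\cP$ coincides with $\cE_\cM$. Hence the opposite arc is idle.

\item \emph{Some completion $D_0$ has a key $g\neq\id$.} We have $\deg(S\cup\gamma(D_0))\leq3L$. So by (T1) there is a pair $p\in gH$, outside $S\cup\gamma(D_0)$, on which $T$ and $gT$ differ. Let $a$ be the arc of $gT$ on $p$ and let $z$ be the opposite arc. Since $g^{-1}D_0$ satisfies (A1) and $p\notin\gamma(D_0)$, we have $a\in D_0$. The arc $a$ is backward and $p\notin S$, so $a$ has been asked and belongs to every completion. The forward arc $z$ has not been asked.

Now let $D$ be any completion. Adding or deleting $z$ changes $g^{-1}D$ by a backward arc which lies on a pair of $H$ and whose opposite arc is present. This affects neither the gap, nor the time, nor the alignment of $g^{-1}D$. As no other permutation can be a key, $z$ is idle.

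\item \emph{Some completion has the key $\id$.} Then every backward arc found so far lies on $H=S_{r+1}$, and for every completion $D$ we have
\begin{equation}\label{rule}
D\in\cP\iff\begin{cases}\gamma(D)\in\cN_{t(D)}&\text{if $D$ satisfies (A1),}\\ \gamma(D)\in\cM&\text{otherwise.}\end{cases}
\end{equation}
Condition (A2) does not appear here because, when it fails, $\gamma(D)$ belongs to none of the families $\cN_j$.
\end{enumerate}

The rest of the proof deals with the third case. As long as no backward arc has been found, we ask the backward arcs on $S_r,S_{r-1},\ldots,S_1$, one star at a time. If none is ever found, every completion satisfies (A1) and has time $r$. Since $\cN_r=\varnothing$, every forward arc is then idle.

Otherwise we stop with a backward arc found on $S_{j+1}$, for some $0\leq j\leq r$, and with none found elsewhere. Let $y$ be the arc opposite to it. The arc $y$ has not been asked and has no influence on the gap. If $j=0$, every completion has time $0$. Then both lines of \eqref{rule} read $\gamma(D)\in\cM$, and $y$ is idle.

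Assume $j\geq1$, and ask the forward arcs on $S_j$. Suppose that they are all absent. Then a completion satisfying (A1) has $S_j\subseteq\gamma(D)$, so its gap has maximum degree greater than $\Delta$ and belongs neither to $\cN_{t(D)}$ nor to $\cM$. Again both lines of \eqref{rule} are equivalent to $\gamma(D)\in\cM$, and $y$ is idle.

So we may assume that some forward arc on $S_j$ is present. Let $z$ be the opposite arc. It has not been asked, and it has no influence on the gap or on condition (A1). Leaving $z$ aside, ask all the remaining backward arcs and all the remaining arcs on $S_j\cup S_{j+1}$. If a backward arc is found on $S_1\cup\cdots\cup S_j$, the time does not depend on $z$, so $z$ is idle. If some pair of $S_{j+1}$ carries only its backward arc, then (A1) fails for every completion, and $z$ is idle too.

In the remaining situation every completion satisfies (A1), and \eqref{rule} becomes
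$$D\in\cP\iff\begin{cases}\gamma(D)\in\cN_{j-1}&\text{if $z\in D$,}\\ \gamma(D)\in\cN_{j}&\text{if $z\notin D$.}\end{cases}$$
The arcs not yet asked are $z$ and the forward arcs on the pairs outside $S_j\cup S_{j+1}$. The backward arcs on these pairs are all absent. Let $I$ and $\delta$ describe the move in $(*)$. Ask the remaining forward arcs on $I$. This determines $\gamma(D)\cap I$, and with it the pair
$$e:=\delta(\gamma(D)\cap I)\notin I.$$
There are two possibilities.
\begin{itemize}
\item $e\in S_j\cup S_{j+1}$. By $(*)$, no completion has its gap in $\cN_{j-1}\sd\cN_j$. So $z$ is idle.
\item $e\notin S_j\cup S_{j+1}$. The forward arc $x$ on $e$ has not been asked. Ask everything except $x$ and $z$. The two gaps that are still possible form a $\delta$-domino. If this domino is disjoint from $\cN_{j-1}\sd\cN_j$, then $z$ is idle. If not, it is contained in one of $\cN_{j-1}$, $\cN_j$ and disjoint from the other, and then $x$ is idle.
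\end{itemize}
The strategy always arrives at an idle arc, so $\cP$ is non-evasive.
\end{proof}

The next example shows that some condition on the signed count of $\cM$ is needed in Theorem \ref{echothm}.

\begin{ex}
The three ways of placing at least one arc on a pair have total sign $-1-1+1=-1$, so $\chi(\cE_\cM)=(-1)^{|E|}\chi(\cM)$. The orbit of an asymmetric digraph has $n!$ elements, all of the same parity. Hence the conclusion of Theorem \ref{echothm} forces $n!$ to divide $\chi(\cM)$. In particular, it fails when $\cM$ consists only of the edgeless graph, that is, when $\cE_\cM$ is the property of containing a tournament.
\end{ex}

\section{Counterexamples to the conjecture}\label{counter}

The gap of the complete digraph is the edgeless graph, and the gap of the empty digraph is $E$. In view of Proposition \ref{fades} and Theorem \ref{echothm}, we need a graph property of bounded degree which contains the edgeless graph and has signed count zero. We obtain it by letting connected components imitate the cycles of a permutation.

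Put $\mu_k:=(-1)^{k-1}(k-1)!$, which is the sum of the signs of the cyclic permutations of a $k$-set. For $k\geq2$ there are as many even as odd permutations of $[k]$. Grouping them by their cycles gives
\begin{equation}\label{signs}
\sum_{\pi}\ \prod_{B\in\pi}\mu_{|B|}=0,
\end{equation}
where $\pi$ runs over the set partitions of $[k]$.

\begin{prop}\label{components}
For every $k\geq1$ there is a graph property $\cC_k$ on $[k]$, consisting of connected graphs of maximum degree at most $500$, such that $\chi(\cC_k)=\mu_k$.
\end{prop}

\begin{proof}
For $k<500$ take all the connected graphs. The family of all graphs on $k\geq2$ vertices has signed count zero. Grouping them by their components, we see that the signed counts of the connected graphs satisfy the recursion \eqref{signs}. They also start with the value $1=\mu_1$, so they are the numbers $\mu_k$.

Let $k\geq500$. For integers $a,b$ with $0.35k<a$ and $a+3\leq b<0.45k$, let $G_{a,b}$ be the graph on $\mathbb{Z}/k\mathbb{Z}$ in which two vertices are adjacent when their difference is in $\{\pm1,\pm2,\pm a,\pm b\}$. It is connected and $8$-regular, and it is even because it has $4k$ edges.

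A triangle of $G_{a,b}$ gives three of these differences with sum zero. Call $\pm a$ and $\pm b$ long. They are represented by integers in the interval $(0.35k,\,0.65k)$, so a triangle cannot use exactly one or exactly three long differences. The sum of two long differences is $0$, or $\pm(b-a)$, or up to sign an integer in $(0.7k,\,0.9k)$. It is never $\pm1$ or $\pm2$ modulo $k$. Hence the triangles are exactly the sets $\{v,v+1,v+2\}$, and the edges lying in two triangles are exactly the edges $\{v,v+1\}$.

It follows that every isomorphism between two of these graphs has the form $v\mapsto\pm v+w$, and all such maps are automorphisms. So the graphs $G_{a,b}$ are pairwise non-isomorphic, and each has $k!/(2k)=(k-1)!/2$ labeled copies. The number of choices for $(a,b)$ is at least
$$\frac{(0.1k-3)(0.1k-4)}{2}\geq 2(k-1).$$

If $k$ is odd, let $\cC_k$ consist of two of these isomorphism classes, so that $\chi(\cC_k)=(k-1)!$. If $k$ is even, take $2(k-1)$ of them, together with the class of the tree formed by three paths of lengths $1$, $2$ and $k-4$ with a common endpoint. This tree is asymmetric and odd. Therefore
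$$\chi(\cC_k)=(k-1)\,(k-1)!-k!=-(k-1)!,$$
as required.
\end{proof}

We now have all the ingredients.

\begin{thm}\label{main}
For every $n\geq10^{14}$ there is a non-evasive digraph property on $[n]$ which contains the complete digraph and does not contain the empty digraph. In particular, Conjecture \ref{conj} is false for all these $n$.
\end{thm}

\begin{proof}
Let $\cM$ be the family of the graphs on $[n]$ in which, for every $k$, each component with $k$ vertices is isomorphic to a member of $\cC_k$. This is a graph property, and its members have maximum degree at most $500$. It contains the edgeless graph and it does not contain $E$. By Proposition \ref{components} and \eqref{signs},
$$\chi(\cM)=\sum_\pi\prod_{B\in\pi}\chi(\cC_{|B|})=0,$$
where $\pi$ runs over the set partitions of $[n]$.

Put $\lambda:=\lceil500\log_2n\rceil+1$. We have
$$54000\,\lambda^2\leq54000\,(500\log_2n+2)^2\leq n.$$
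Indeed, at $n=10^{14}$ the middle term is less than $3\cdot10^{13}$, and its ratio to $n$ decreases afterwards. By Proposition \ref{fades}, $\cM$ is $(m,\Delta)$-fading with $m=3\lambda n-1$ and $\Delta=3\lambda-1$. The integer
$$L:=\left\lceil\frac{3m+1}{n}\right\rceil(\Delta+1)=27\lambda^2$$
satisfies $2\ln n\leq L\leq n/2000$. So Theorem \ref{echothm} provides a non-evasive digraph property $\cP$ that differs from $\cE_\cM$ only on asymmetric digraphs. The complete digraph belongs to $\cE_\cM$, the empty digraph does not, and neither is asymmetric. Hence $\cP$ is the required property.
\end{proof}

\begin{oss}
Theorem \ref{main} puts no arithmetic restriction on $n$. So, for large prime powers $n$, monotonicity in the theorem of Kahn, Saks and Sturtevant \cite{KSS} on digraphs cannot be weakened to the condition that the two extreme digraphs are separated. This contrasts with \cite{RV}, where that condition suffices when the number of \emph{variables} is a prime power.
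\end{oss}

\begin{oss}
We have not tried to optimize the bound $10^{14}$, and we do not know the smallest $n$ for which Conjecture \ref{conj} fails. Our strategy is only guaranteed to save one question.
\end{oss}

\begin{oss}\label{limits}
The properties constructed here are not monotone, so they do not contradict Karp's conjecture. The proof also depends on having two arcs on each pair. It does not decide the analogue of Conjecture \ref{conj} for undirected graphs.
\end{oss}

\medskip
\noindent{\bf AI disclosure}. This paper was written by an AI system. No proof relies on a computer calculation.

\end{document}
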